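\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}{Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}

\title[Generic minimality and rigidity of strong foliations]{Generic minimality and rigidity of strong unstable foliations}
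\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the strong unstable foliation of a $C^r$ generic transitive Anosov diffeomorphism with expanding center is minimal, for every $r\in[1,\infty]$ and every dimension of the center. The proof extends to mixing partially hyperbolic diffeomorphisms with the SH property. When the center is one-dimensional and $r>1$, minimality holds on a $C^1$ open and $C^r$ dense set. This is the statement that Avila, Crovisier and Wilkinson set as their goal.

On nilmanifolds, with one-dimensional center, no genericity is needed. For every $C^{1+}$ Anosov diffeomorphism of this kind, the leaves of any proper invariant strong unstable lamination are homogeneous in Franks--Manning coordinates, and so are their closures. It follows that minimality is a $C^1$ open condition, and that it always holds on $\TT^d$ when the linear part is irreducible.
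\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $f$ be a partially hyperbolic diffeomorphism of a closed connected manifold $M$, with splitting $TM=E^{uu}\oplus E^c\oplus E^s$, and let $\W^{uu}$ be its strong unstable foliation. A \emph{$uu$-lamination} is a nonempty compact union of leaves of $\W^{uu}$. The foliation is \emph{minimal} if $M$ is the only $uu$-lamination.

For affine maps of homogeneous spaces, the closures of the leaves are homogeneous, by Ratner's theorem \cite{Ratner}. Avila, Crovisier and Wilkinson \cite[Problem 1]{ACW} ask what remains of this picture for nonlinear maps. We consider two forms of their question.

\begin{problem}\label{p.generic}
Is $\W^{uu}$ minimal for a typical mixing $f$, in the $C^r$ topology?
\end{problem}

\begin{problem}\label{p.classify}
When $\W^{uu}$ is not minimal, what are the invariant $uu$-laminations?
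\end{problem}

Both questions are already difficult for Anosov diffeomorphisms. Denote by $\cA^r_c(M)$ the set of transitive $C^r$ Anosov diffeomorphisms of $M$ that are partially hyperbolic, with a uniformly expanded center bundle of dimension $c\geq1$. For these maps the unstable foliation, tangent to $E^u=E^{uu}\oplus E^c$, is minimal, but $\W^{uu}$ need not be.

Most earlier work concerns a one-dimensional center. Among robustly transitive maps, one of the two strong foliations is minimal on a $C^1$ open and dense set \cite{BDU,HHU}. Pujals and Sambarino \cite{PS} introduced the SH property, which makes the minimality of $\W^s$ robust. Numerical evidence for the minimality of $\W^{uu}$ on $\TT^3$ was given in \cite{GMK}, and $C^r$ density of minimality was proved for a class of skew products on $\TT^4$ in \cite{COP}.

The closest work to ours is \cite{ACW}. It shows that in $\cA^r_1(M)$, $r>1$, minimality is $C^1$ robust whenever $E^{uu}\oplus E^s$ is not integrable. It also states as an aim (Theorem A there) that minimality is $C^1$ open and $C^r$ dense in $\cA^r_1(M)$, and defers the proof of density. Crovisier and Potrie \cite{CP} have since settled the $C^1$ version of Problem~\ref{p.generic} for one-dimensional center. Their perturbations are specific to the $C^1$ topology, and they ask about the $C^r$ case. Our first result covers all topologies and all center dimensions.

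\begin{maintheorem}\label{t.A}
Let $M$ be a closed connected manifold, $r\in[1,\infty]$ and $c\geq 1$.
\begin{enumerate}
\item The maps with minimal $\W^{uu}$ form a dense G$_\delta$ subset of $\cA^r_c(M)$ in the $C^r$ topology.
\item If $c=1$ and $r>1$, they contain a $C^1$ open and $C^r$ dense subset.
\end{enumerate}
The same holds among the maps preserving a given smooth volume.
\end{maintheorem}

We turn to Problem~\ref{p.classify}. Let $M=\Gamma\backslash N$ be a nilmanifold, for instance a torus. By the theorem of Franks and Manning \cite{Franks,Manning}, any Anosov diffeomorphism $f$ of $M$ satisfies $h\circ f=A\circ h$, where $h$ is a homeomorphism and $A$ is a hyperbolic automorphism. Let $N^u\subset N$ be the unstable subgroup of $A$. A \emph{codimension one factor} of $A$ is a map $\pi\colon M\to\TT^q$ with connected fibers, induced by a surjective homomorphism $\pi\colon N\to\RR^q$, such that $\pi\circ A=B\circ\pi$ for a hyperbolic automorphism $B$ whose unstable space is a line.

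\begin{maintheorem}\label{t.B}
Let $M$ be a nilmanifold and $f\in\cA^r_1(M)$, $r>1$. Suppose that $\W^{uu}$ is not minimal. Then $f$ has an invariant $uu$-lamination different from $M$, and $A$ has a codimension one factor $\pi$ with the following property. For every invariant $uu$-lamination $\Lambda\neq M$ and every $x\in\Lambda$:
\begin{enumerate}
\item $h(\W^{uu}(x))$ is the orbit of $h(x)$ under the group $N^u\cap\ker\pi$;
\item the closure of $\W^{uu}(x)$ is the fiber of $\pi\circ h$ through $x$.
\end{enumerate}
In particular $\Lambda=(\pi\circ h)^{-1}(K)$ for a compact $B$-invariant set $K\subset\TT^q$.
\end{maintheorem}

We assume neither dynamical coherence nor partial hyperbolicity of $A$. The situation described does occur. If $A=A'\times B$ on $\TT^2\times\TT^2$ and $A'$ expands more than $B$, then $\TT^2\times K$ is an invariant $uu$-lamination for every nonempty compact $B$-invariant set $K$.

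\begin{maincorollary}\label{c.C}
Let $f\in\cA_1^r(\TT^d)$, $r>1$. If the linear part of $f$ is irreducible over $\QQ$, then $\W^{uu}$ is minimal. On any nilmanifold, the same conclusion holds provided that no irreducible factor of the characteristic polynomial of $f^*$ on $H^1(M,\QQ)$ has exactly one root outside the unit circle.
\end{maincorollary}

The case $d=3$, where irreducibility is automatic, has been announced by Avila, Crovisier, Eskin, Potrie, Wilkinson and Zhang (see \cite{ACW}). The classification also removes, on nilmanifolds, the non-integrability hypothesis from the robustness theorem of \cite{ACW}.

\begin{maintheorem}\label{t.D}
If $M$ is a nilmanifold and $r>1$, then the set of all maps with minimal $\W^{uu}$ is $C^1$ open in $\cA^r_1(M)$.
\end{maintheorem}

Two questions are left open. We do not know whether the generic set in Theorem~\ref{t.A} has dense interior when $c\geq2$, nor whether Theorem~\ref{t.B} holds for $r=1$.

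Several ideas below come from earlier work. The plan of proving density by a probabilistic perturbation argument in blenders is mentioned, without details, in \cite{ACW}. Arguments that combine many independent local perturbations with a union bound appear in \cite{MY,ACW21}. Proposition~\ref{p.drift} is a version of the topological drift of \cite{ACW} in which the two crossing leaves may be distinct, and the counting argument in Lemma~\ref{l.upgrade} is taken from \cite{CPS,ACW}. The main new ingredients are a measure estimate that tolerates a non-conformal center (Lemma~\ref{l.thin} and Proposition~\ref{p.strip}), and the flatness of leaves that do not cross their translates (Proposition~\ref{p.flat}).

\section{The SH property and statements of the perturbation results}

Partial hyperbolicity is understood in the pointwise sense. The three bundles are nontrivial, and their dimensions are fixed in each space of maps that we consider.

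\subsection{Sections}
We use the formulation of the SH property by sections, as in \cite{ACW}. We write $\W^{uu}_R(x)$ for the closed ball of radius $R$ about $x$ in its leaf, and call it a \emph{plaque}.

\begin{definition}
A \emph{section} is a compact set $K$ with $f(K)\subset K$ that meets every plaque of some fixed radius. It is \emph{expanding} if there are $C,\chi>0$ such that $\|Df^nv\|\geq C^{-1}e^{\chi n}\|v\|$ for all $v\in E^c|_K$ and $n\geq0$. The map $f$ has the \emph{SH property} if it has an expanding section.
\end{definition}

For $f\in\cA^r_c(M)$, the manifold $M$ is itself an expanding section. We quote two results. They are used only in the corollaries of this section.

\begin{theorem}[\cite{PS}]\label{t.PS}
The SH property is $C^1$ open. If $f$ has the SH property and $\W^s$ is minimal, then every $g$ that is $C^1$ close to $f$ has a minimal foliation $\W^s_g$, and so is topologically mixing.
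\end{theorem}

\begin{theorem}[{\cite[Theorem B and \S1.5]{ACW}}]\label{t.ACW}
Let $f$ be a $C^{1+}$ partially hyperbolic diffeomorphism with $\dim E^c=1$ and the SH property. Assume that $\W^s$ and $\W^{uu}$ are minimal and that $E^{uu}\oplus E^s$ is not integrable. Then $\W^{uu}_g$ is minimal for every $C^{1+}$ diffeomorphism $g$ that is $C^1$ close to $f$.
\end{theorem}

\subsection{The perturbation theorem}
Fix a smooth volume on $M$. Part~\ref{part1} proves the next two statements. In them $f$ is only $C^1$ and need not preserve the volume, and the center has any dimension.

\begin{maintheorem}\label{t.E}
Let $f$ be a topologically mixing, partially hyperbolic $C^1$ diffeomorphism with the SH property, and let $V\subset M$ be open and nonempty. There are smooth volume-preserving diffeomorphisms $\psi$, arbitrarily $C^\infty$ close to the identity, such that every strong unstable leaf of $\psi\circ f$ meets $V$.
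\end{maintheorem}

\begin{proposition}\label{p.nonint}
Let $f$ be a partially hyperbolic $C^1$ diffeomorphism with the SH property. There are smooth volume-preserving diffeomorphisms $\psi$, arbitrarily $C^\infty$ close to the identity, such that $E^{uu}_g\oplus E^s_g$ is non-integrable for all $g$ in a $C^1$ neighborhood of $\psi\circ f$.
\end{proposition}

Perturbations like the second one are standard in the study of accessibility. We include a proof in order to cover all real values of $r$.

\subsection{Consequences}
Let $r\in[1,\infty]$. Both corollaries also hold, with the same proofs, among volume-preserving maps.

\begin{corollary}\label{c.generic}
For a $C^r$ generic diffeomorphism with the SH property, $\W^{uu}$ is minimal if and only if the diffeomorphism is topologically mixing.
\end{corollary}

\begin{proof}
Let $\cO_V$ be the set of maps all of whose strong unstable leaves meet $V$. It is open, because $M$ is compact and plaques depend continuously on the point and on the map. By Theorem~\ref{t.E}, every mixing map with the SH property lies in the $C^r$ closure of $\cO_V$. Let $V$ run over a countable basis of $M$, and discard the nowhere dense sets $\partial\cO_V$. Each remaining mixing map lies in every $\cO_V$, so its foliation $\W^{uu}$ is minimal. Conversely, if $\W^{uu}$ is minimal then large plaques are almost dense, which implies mixing.
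\end{proof}

\begin{corollary}\label{c.open}
Let $\mathcal S^r$ be the set of partially hyperbolic $C^r$ diffeomorphisms with the SH property and minimal $\W^s$. The maps with minimal $\W^{uu}$ form a dense G$_\delta$ subset of $\mathcal S^r$. They contain a $C^1$ open and $C^r$ dense subset
\begin{enumerate}
\item of $\mathcal S^r$, if $\dim E^c=1$ and $r>1$;
\item of $\{f\in\mathcal S^r: f^{-1}\text{ has the SH property}\}$, for any $\dim E^c$ and any $r$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{t.PS}, the set $\mathcal S^r$ is open and consists of mixing maps. Hence $\bigcap_V\cO_V$ is dense in it, by Corollary~\ref{c.generic}. For (1), intersect with the open and dense set given by Proposition~\ref{p.nonint}, and apply Theorem~\ref{t.ACW}. For (2), apply Theorem~\ref{t.PS} to $f^{-1}$.
\end{proof}

The stable foliation of a transitive Anosov diffeomorphism is minimal, so $\cA^r_c(M)$ is an open subset of $\mathcal S^r$. Theorem~\ref{t.A} follows.

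\section{Preliminaries on cones and plaques}

\subsection{Cones}
Set $d=\dim M$, $u=\dim E^{uu}$, $c=\dim E^c$, $E^{cu}=E^{uu}\oplus E^c$ and $E^{cs}=E^c\oplus E^s$. We use an adapted metric \cite{Gourmelon} for which the three bundles are nearly orthogonal. The cones
\[
\cC^{uu}_\theta=\{\|v^{cs}\|\leq\theta\|v^{uu}\|\},\qquad
\cC^{cu}_\theta=\{\|v^{s}\|\leq\theta\|v^{cu}\|\}
\]
are then forward invariant. The aperture $\theta$ will always be small. Fix $1<\lambda<L$ such that $Df$ expands the vectors of $\cC^{uu}_\theta$ by at least $\lambda$, and $\|Dg^{\pm1}\|<L$ for $g$ near $f$.

\subsection{Disks}\label{ss.disks}
A \emph{$\theta$-disk} of radius $R$ is a compact ball of radius $R$, for the induced metric, in a $u$-dimensional $C^1$ submanifold without boundary that is tangent to $\cC^{uu}_\theta$. Its image under $f$ contains a $\theta$-disk of radius $\lambda R$ about the image of its center. If $D$ is such a disk and $R'<R$, then $D(R')$ denotes the concentric disk of radius $R'$. We define $(u+c)$-dimensional disks tangent to $\cC^{cu}_\theta$ in the same way.

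Fix $R_0>0$ so that disks of either kind with radius at most $R_0$ are nearly flat graphs in exponential charts. On them, induced and ambient distances agree up to a factor $1.1$. We will use the following consequence of the Arzel\`a--Ascoli theorem and the unique integrability of $E^{uu}$ \cite{HPS}. If $\theta_k\to0$, then $\theta_k$-disks of radius $R\leq R_0$ whose centers tend to $x$ converge to $\W^{uu}_R(x)$ in the $C^1$ topology.

\subsection{Dependence of plaques on the base point}
We recall the proof of the next fact, since we need it for $C^1$ maps and with uniform constants.

\begin{lemma}\label{l.holder}
For every small $\rho>0$ there are $C,\alpha>0$ such that, for $g$ $C^1$ close to $f$ and $x,x'$ close to each other, $\W^{uu}_{g,2\rho}(x')$ lies in the $Cd(x,x')^\alpha$-neighborhood of $\W^{uu}_{g,3\rho}(x)$.
\end{lemma}

\begin{proof}
Given $y'\in\W^{uu}_{g,2\rho}(x')$, take $y\in\W^{uu}_{g,3\rho}(x)$ with $\exp_{y'}^{-1}(y)\in E^{cs}$. Put $v_j=\exp^{-1}_{g^{-j}y'}(g^{-j}y)$, and let $k$ be the largest integer with $L^{3k}d(x,x')\leq\rho$. During $k$ backward iterates, the two plaques stay in a ball of radius $O(\rho)$. For $\rho$ small, $v_j$ therefore stays in a narrow cone about $E^{cs}$. By domination there are a constant $\nu<1$ and numbers $\mu_j\leq L$ such that $\|v_j\|\leq\mu_j\|v_{j+1}\|$, while the same step multiplies lengths in the plaques by at most $\nu/\mu_j$. Bounding $\|v_k\|$ by the triangle inequality through $g^{-k}x'$ and $g^{-k}x$ gives
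\[
d(y,y')\leq5\rho\nu^k+L^{2k}d(x,x')\leq 5\rho\nu^k+\rho L^{-k}.\qedhere
\]
\end{proof}

\part{Generic minimality via random perturbations}\label{part1}

In this part $f$ is a partially hyperbolic $C^1$ diffeomorphism with the SH property.

Here is the plan. We find an invariant set $K_0$ on which every leaf accumulates, and we perturb $f$ away from it, by independent random translations of size $s^b$ in balls of size $s$. A leaf through $K_0$ crosses many of these balls. At each crossing it has a small chance of being sent to $V$ along an orbit that avoids the perturbation until its last few steps. The point is to show that this chance is at least an arbitrarily small power of $s$. The probability that all crossings fail is then smaller than any power of $s$, and only polynomially many leaves have to be tested.

\section{Thin sections}

\subsection{Sections of small entropy}
The next lemma selects, in every disk, orbits along which the center expands, and it selects few of them.

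\begin{lemma}\label{l.thin}
Let $K$ be an expanding section. There are $\chi,R_K>0$ with the following property. Let $R\in(0,R_K)$ and $\kappa>0$, and let $Z$ be a compact set disjoint from $K$ with $f(Z)\subset Z$. Then there are $m\geq1$ and compact sets $G\subset\operatorname{int}\widehat G$, with $\widehat G\cap Z=\emptyset$, such that for all small $\theta$:
\begin{enumerate}[(a)]
\item every $\theta$-disk of radius $2R$ contains a point $y$ with $f^{jm}y\in G$ for all $j\geq0$;
\item for every $\theta$-disk $D$ of radius $5R$ and every $k\geq1$, the set
\[
\{f^{km}y:\ y\in D(4R),\ f^{jm}y\in\widehat G\text{ for }0\leq j<k\}
\]
is covered by at most $e^{\kappa km}$ $\theta$-disks of radius $4R$ contained in $f^{km}(D)$;
\item $\|Df^mv\|\geq e^{\chi m}\|v\|$ for every $v\in\cC^{cu}_\theta$ based in $\widehat G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $E^{cu}$ is uniformly expanded along $K$. So we can choose $n_*$, $\chi$ and $R_K<R_0/10$ such that $Df^{n_*}$ expands $\cC^{cu}_\theta$ by $e^{2\chi n_*}$ on the $4R_K$-neighborhood of $K$, for all small $\theta$.

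Fix $R$. Cover $M$ by finitely many foliation boxes $\phi_i\colon[0,1]^u\times[0,1]^{d-u}\to M$ for $\W^{uu}$, whose slices $\phi_i([0,1]^u\times\{\cdot\})$ have leaf diameter less than $R$. Each slice contains a plaque of uniform radius. Hence the number of slices that meet a given $\W^{uu}_{5R}(x)$ is bounded, and for some $\ell$ the set $K'=f^{-\ell}(K)$ meets every slice. Note that $K'\cap Z=\emptyset$.

Cut $[0,1]^{d-u}$ into equal closed cubes $Q$. For each $i$ and $Q$, choose $t$ so that $\phi_i(\{t\}\times Q)$ meets $K'$, and let $\Sigma$ be the union of these sets. This compact set meets every plaque of radius $R$. It meets every plaque of radius $5R$ in at most $C_0$ points, where $C_0$ does not depend on the size of the cubes. If the cubes are small, $\Sigma$ lies in an arbitrarily small neighborhood of $K'$. Define the compact set
\[
G_0=\bigcup_{p\in\Sigma}f^{-m}\big(\W^{uu}_{2R}(f^mp)\big).
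\]
Choose $m$ large, and then the cubes small. We obtain $C_0\leq e^{\kappa m}$, $\lambda^m>20$ and $G_0\cap Z=\emptyset$. Moreover $d(f^jy,K)\leq3R$ for $y\in G_0$ and $\ell\leq j\leq m$. So, near $G_0$, the map $Df^m$ expands $\cC^{cu}_\theta$ by at least $L^{-\ell-n_*}e^{2\chi(m-\ell-n_*)}\geq e^{\chi m}$. This gives (c) for any small enough neighborhood $\widehat G$ of $G_0$.

The set $f^m(\W^{uu}_{4R}(x)\cap G_0)$ is covered by the plaques $\W^{uu}_{2R}(f^mp)$ with $p\in\Sigma\cap\W^{uu}_{9R/2}(x)$, and there are at most $C_0$ of them. By the compactness property of \S\ref{ss.disks}, the following holds when the neighborhood $\widehat G$ and $\theta$ are small. For every $\theta$-disk $D$ of radius $5R$, there are at most $C_0$ $\theta$-disks $D_i\subset f^m(D)$ of radius $5R$ such that the $D_i(4R)$ cover $f^m(D(4R)\cap\widehat G)$. Induction on $k$ gives (b).

Finally let $G\subset\operatorname{int}\widehat G$ be a compact neighborhood of $G_0$. Every plaque of radius $3R/2$ contains a subset of $G_0$ whose image under $f^m$ is a plaque of radius $2R$. By compactness again, for small $\theta$ every $\theta$-disk of radius $2R$ contains a subset of $G$ whose image under $f^m$ is a $\theta$-disk of radius $2R$. Repeating this and intersecting the nested compact sets gives (a).
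\end{proof}

\subsection{Two disjoint sections}

\begin{lemma}\label{l.two}
There are disjoint, compact, forward invariant sets $K_1,K_2$ and constants $\theta_1,R_1,a>0$, with $R_1<R_0/2$, such that:
\begin{enumerate}
\item $K_1$ is an expanding section and meets every $\theta_1$-disk of radius $R_1$;
\item for every small $\rho>0$ there is $\ell$ such that, for all small $s>0$ and all $x\in M$, the set $\W^{uu}_\rho(x)\cap f^{-\ell}(K_2)$ contains at least $s^{-a}$ points that are $s$-separated.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.thin} with $Z=\emptyset$ and $\kappa<\log\lambda$. Put
\[
F=\bigcap_{j\geq0}f^{-jm}(G),\qquad K_1=F\cup f(F)\cup\dots\cup f^{m-1}(F).
\]
Then (1) follows from (a) and (c). By (b), the set $F\cap\W^{uu}_{4R}(x)$ is covered by $e^{\kappa km}$ sets of diameter at most $8R\lambda^{-km}$, for every $k$. It therefore contains no arc, and $K_1$ is nowhere dense in every leaf.

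By compactness there is $\eta>0$ such that each plaque of radius $1$ contains two plaques of radius $\eta$, at leaf distance at least $\eta$ from each other and at distance at least $\eta$ from $K_1$. Choose $p$ with $\lambda^p\eta\geq1$, and put
\[
F'=\{y: d(f^{jp}y,K_1)\geq\eta\text{ for all }j\geq0\},\qquad K_2=F'\cup\dots\cup f^{p-1}(F').
\]
Since $K_1$ is forward invariant, it is disjoint from $K_2$. The image under $f^p$ of each of the two small plaques contains a plaque of radius $1$, so the choice between two plaques can be repeated indefinitely. Thus, for every $k$, each plaque of radius $1$ contains $2^k$ points of $F'$ at mutual leaf distance at least $\eta L^{-kp}$. Pulling back by $f^\ell$, where $\lambda^\ell\rho\geq1$, gives (2) for any $a<\log2/(p\log L)$.
\end{proof}

\subsection{Where to perturb}\label{ss.Y}
Let $K_0=\bigcap_{n\geq0}f^n(K_1)$. It is an invariant hyperbolic set with stable bundle $E^s$. Fix $\rho\ll R_0$, small enough for Lemma~\ref{l.holder} and such that $10\rho<d(K_1,K_2)$. Take $\ell$ from Lemma~\ref{l.two} and define the compact set
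\[
Y=f^{-\ell}(K_2)\cap\bigcup_{x\in K_0}\W^{uu}_\rho(x).
\]
It is disjoint from $K_1$, and $d(Y,K_2)>9\rho$. Fix $T\geq\ell$ with
\begin{equation}\label{e.T}
2\rho\lambda^{-T}<\tfrac12d(Y,K_1).
\end{equation}
For $y\in Y$ and $j\geq T$ we have $f^jy\in K_2$ and $d(f^{-j}y,K_0)\leq\rho\lambda^{-j}$. In particular $Y$ contains no periodic point. By compactness there is $\sigma>0$ such that, for all $y\in Y$,
\begin{equation}\label{e.Y}
d(f^jy,Y)>\sigma\ \text{ if }|j|\geq T,\qquad d(f^jy,y)>\sigma\ \text{ if }j\neq0.
\end{equation}

\section{Preparation for the proof of Theorem~\ref{t.E}}

Fix a number $b>2\log L/\log\lambda$. For small $s>0$ set
\[
\delta=s^b,\qquad n_0=\lceil2\log(1/s)/\log\lambda\rceil .
\]
Then $\lambda^{n_0}s\to\infty$ and $L^{n_0}\delta\to0$ as $s\to0$. Let $P=B^u(s)\times B^c(\delta)$, a product of closed balls in $\RR^u\times\RR^c$.

A \emph{$(C_1,\theta)$-strip} is a $C^1$ embedding $\Phi\colon P\to M$ such that $D\Phi$ changes norms by a factor between $C_1^{-1}$ and $C_1$, sends $\RR^u\times\{0\}$ into $\cC^{uu}_\theta$, and sends $\RR^u\times\RR^c$ into $\cC^{cu}_\theta$. We view it as a family of disks $\Phi(\cdot,w)$, indexed by a center displacement $w$.

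\begin{proposition}\label{p.strip}
Assume that $f$ is topologically mixing, and let $V_0$ be a nonempty open set. There are $\theta,C_2>0$, integers $m,n_1$ and a compact set $\widehat G$ disjoint from $K_2$ with the following property. For every $C_1$ and every small enough $s$, there is $n=n_0+km\leq C_2\log(1/s)$ such that, for every $(C_1,\theta)$-strip $\Phi$, a proportion at least $s^{a/6}$ of the parameters $w\in B^c(\delta)$ admit a point $y=\Phi(t,w)$ with:
\begin{enumerate}[(i)]
\item $d(f^jy,f^j\Phi(0,0))\leq\rho$ for $0\leq j\leq n_0$;
\item $f^{n_0+jm}y\in\widehat G$ for $0\leq j\leq k$;
\item $f^{n+n_1}y\in V_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 0: constants.}
We apply Lemma~\ref{l.thin} to $K=K_1$ and $Z=K_2$, with $R\leq\rho/5$. Once $m$ is known, $k$ will be the least integer such that
\begin{equation}\label{e.k}
e^{-\chi km}L^{n_0}\leq\delta^2.
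\end{equation}
Whatever the value of $m$, we then have $n\leq C_2\log(1/s)$ for small $s$, with $C_2$ depending only on $\lambda,L,\chi,b$. So we may first choose $\kappa=a/(18C_2)$, and then take $m,G,\widehat G$ from the lemma.

Choose $\eps$ with $3\eps L^m<\min\{R,d(G,M\setminus\widehat G)\}$. We also take $\eps$ and $\theta$ so small that the following holds. The logarithms of the Jacobians of $f$ along two $u$-planes in $\cC^{uu}_\theta$, based at points $3\eps L^m$-close to each other, differ by at most $\kappa/4$; and likewise for two $(u+c)$-planes in $\cC^{cu}_\theta$.

There are $n_1$ and $\eps'>0$ such that every $(u+c)$-disk of radius $\eps$ tangent to $\cC^{cu}_\theta$ contains, in its interior, a disk of radius $\eps'$ that $f^{n_1}$ maps into $V_0$. Indeed, the local stable manifolds through the concentric disk of radius $\eps/2$ cover a ball of uniform size. By mixing, for $n_1$ large, the image under $f^{n_1}$ of any ball of this size meets a fixed open set with closure in $V_0$. The claim follows from the contraction of stable manifolds and the uniform continuity of $f^{n_1}$.

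Below, $C$ denotes constants that do not depend on $s$ or $\Phi$.

\smallskip
\textbf{Step 1: a good point in each disk.}
For $w\in B^c(\delta)$, the set $f^{n_0}\Phi(B^u(s/2)\times\{w\})$ contains a $\theta$-disk $D_w$ of radius $5R$ centered at $f^{n_0}\Phi(0,w)$. For $|w|\leq\delta/2$, use (a) to choose $p_w=(t_w,w)$ such that
\[
f^{n_0}\Phi(p_w)\in D_w(2R),\qquad f^{n_0+jm}\Phi(p_w)\in G\ \text{ for all }j\geq0.
\]

Give $P$ the metric pulled back by $f^n\circ\Phi$, and denote its open balls by $B_*$. Consider a path starting at $p_w$, of length at most $3\eps$ in this metric. We claim that its image under $f^{n_0+jm}\circ\Phi$ has length at most $3\eps e^{-\chi(k-j)m}$, for $0\leq j\leq k$. This is clear for $j=k$. If it holds for $j+1$, the image at time $n_0+jm$ has length at most $3\eps L^m$. It therefore lies in $\widehat G$, and (c) gives the claim for $j$.

By \eqref{e.k}, the images at times $0,\dots,n_0$ have length at most $3\eps\delta^2$. Consequently:
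\begin{itemize}
\item[--] $B_*(p_w,3\eps)$ has Euclidean diameter $O(\delta^2)$, and stays away from $\partial P$;
\item[--] the images of its points stay $3\eps L^m$-close to those of $p_w$ up to time $n$, and satisfy (ii).
\end{itemize}

We also claim that
\begin{equation}\label{e.inD}
f^{n_0}\Phi(t,w')\in D_{w'}(3R)\quad\text{for all }(t,w')\in B_*(p_w,3\eps).
\end{equation}
Join $0$ to $t_w$ by a path whose image in $D_w$ has length at most $2R$, and continue by the segment to $t$. The image of this path under $f^{n_0}\Phi(\cdot,w')$ stays within ambient distance $2R+O(L^{n_0}\delta)$ of the center of $D_{w'}$. So it never reaches the boundary of $D_{w'}(3R)$. This proves \eqref{e.inD}, which implies (i) because $f^{-1}$ contracts these disks and $3R+O(L^{n_0}\delta)\leq\rho$.

\smallskip
\textbf{Step 2: counting.}
Let $p_1,\dots,p_I$ be a maximal $2\eps$-separated subset of $\{p_w:|w|\leq\delta/2\}$, for the pulled back metric. The balls $B_*(p_i,\eps)$ are disjoint. By Step 0, each contains a ball $B'_i$ of radius $\eps'$ on which (iii) holds. Let $\cG\subset B^c(\delta)$ be the projection of $\bigcup_iB'_i$. It remains to bound the Lebesgue measure $|\cG|$ from below.

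For a Borel set $X\subset P$, let $v_w(X)$ be the $u$-dimensional volume of $X\cap(B^u(s)\times\{w\})$ in the pulled back metric, and put $\nu(X)=\int v_w(X)\,dw$. The density of $\nu$ with respect to the pulled back $(u+c)$-volume is the Jacobian of $f^n\Phi(\cdot,w)$ divided by the Jacobian of $f^n\Phi$. By Steps 0 and 1, on $B_*(p_i,3\eps)$ this density is within a factor $Ce^{\kappa n/2}$ of its value at $p_i$. Hence
\[
\nu(B_*(p_i,3\eps))\leq Ce^{\kappa n}\nu(B'_i).
\]
For $|w|\leq\delta/2$, the union of the balls $B_*(p_i,3\eps)$ contains $B_*(p_w,\eps)$, so its volume $v_w$ is at least $C^{-1}$. On the other hand, \eqref{e.inD}, (ii) and Lemma~\ref{l.thin}(b) give $v_w(\bigcup_iB'_i)\leq Ce^{\kappa n}$ for every $w$. Therefore
\[
C^{-1}\delta^c\leq\nu\Big(\bigcup_iB_*(p_i,3\eps)\Big)\leq Ce^{\kappa n}\,\nu\Big(\bigcup_iB'_i\Big)\leq C^2e^{2\kappa n}|\cG|.
\]
Since $e^{2\kappa n}\leq s^{-a/9}$, the proportion of $\cG$ in $B^c(\delta)$ exceeds $s^{a/6}$ for small $s$.
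\end{proof}

\section{Random perturbations: proof of Theorem~\ref{t.E}}

Fix nonempty open sets $V_0,V_1$ with $\overline{V_0}\subset V_1$ and $\overline{V_1}\subset V$, and an integer $k_0\geq1$. We look for $\psi$ that is $C^{k_0}$ close to the identity. Take $b>\max\{k_0,2\log L/\log\lambda\}$ and apply Proposition~\ref{p.strip}. All estimates $O(\cdot)$ and $o(1)$ refer to $s\to0$, and are uniform in the points and parameters chosen.

\subsection{The random map}\label{ss.random}
Fix a finite atlas in which the volume is Lebesgue measure. For $z\in Y$, choose a chart in which $z$ is uniformly far from the boundary, and translate it so that $z=0$. Choose also a linear isometry $\RR^c\to E^c(z)$. For $w\in\RR^c$, let $(v_1,\dots,v_d)$ be the coordinates of its image, and set
\[
X_{z,w}=\frac1{d-1}\sum_{i,j}\frac{\partial}{\partial x_j}\Big[\varphi(x/s)\,(v_ix_j-v_jx_i)\Big]\frac{\partial}{\partial x_i}.
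\]
Here $\varphi$ is a fixed bump function, equal to $1$ on a large ball. This vector field is divergence free, linear in $w$, and supported in a ball of radius $O(s)$ about $z$. On $B(z,5s)$ it is the constant field $v$.

Let $\cZ$ be a maximal $s$-separated subset of $Y$. Let $\omega=(w_z)_{z\in\cZ}$ be a family of independent variables, uniformly distributed in $B^c(\delta)$. Denote by $\psi_\omega$ the time-one map of $\sum_zX_{z,w_z}$, and put $g=g_\omega=\psi_\omega\circ f$. The supports have bounded overlap, so the sum has $C^{k_0}$ norm $O(s^{b-k_0})$. Thus $\psi_\omega$ tends to the identity in the $C^{k_0}$ topology. It moves points by $O(\delta)$, and is supported in an $O(s)$-neighborhood of $Y$. In particular $g=f$ near $K_1$.

\subsection{A single leaf}
Set $n_2=T+n+n_1$.

\begin{lemma}\label{l.single}
For small $s$ and every $x\in K_0$, the probability that $g^{n_2}(\W^{uu}_{g,2\rho}(x))$ misses $V_1$ is at most $\exp(-s^{-a/6})$.
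\end{lemma}

\begin{proof}
\emph{Choice of independent sites.} By Lemma~\ref{l.two}, the set $Y\cap\W^{uu}_{f,\rho}(x)$ contains $s^{-a/2}$ points that are $\sqrt s$-separated. Say that two of them conflict if one is $\sqrt s$-close to an iterate $f^j$, $0<|j|<T$, of the other. Each point conflicts with a bounded number of others. Using \eqref{e.Y}, we can therefore select $y_1,\dots,y_J$ among them, with $J\geq s^{-a/3}$, such that
\begin{equation}\label{e.sep}
d(f^jy_i,y_{i'})\geq\sqrt s\quad\text{unless $j=0$ and $i=i'$.}
\end{equation}
Choose $z_i\in\cZ$ with $d(z_i,y_i)\leq s$. We condition on all the coordinates of $\omega$ except $w_{z_1},\dots,w_{z_J}$.

\emph{The strips.} Let $\zeta_i\colon B^u(s)\to\W^{uu}_f(y_i)$ be a nearly isometric graph parametrization with $\zeta_i(0)=y_i$. For $|j|\leq T$, the point $g^{T+j}f^{-T}\zeta_i(t)$ is $O(s)$-close to $f^jy_i$. By \eqref{e.sep}, the point
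\[
\Phi_i(t,w)=g^{2T}f^{-T}\zeta_i(t)
\]
depends on the free coordinates only through $w=w_{z_i}$, which acts only at the step landing near $y_i$.

At that step the flow line stays in $B(z_i,5s)$. By the variation of constants formula, the derivative of $\psi_\omega$ with respect to $w$ is then $o(1)$-close to an isometry from $\RR^c$ onto $E^c(y_i)$. Since $g\to f$ in the $C^1$ topology, $D\Phi_i$ is $o(1)$-close, in a chart, to $Df^T(y_i)$ composed with a fixed linear map that sends $\RR^u$ and $\RR^c$ isometrically onto $E^{uu}(y_i)$ and $E^c(y_i)$. For small $s$, the map $\Phi_i$ is thus a $(C_1,\theta)$-strip, with $C_1$ depending only on $f$ and $T$.

By \eqref{e.T}, the disk $f^{-T}(\W^{uu}_{f,3\rho/2}(x))$ and all its backward iterates avoid the support of $\psi_\omega$. This disk therefore lies in the strong unstable leaf of $g$ through $f^{-T}x=g^{-T}x$. As $g^Tf^{-T}$ is $C^1$ close to the identity, we get
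\begin{equation}\label{e.leaf}
\Phi_i(t,w_{z_i})\in g^T\big(\W^{uu}_{g,2\rho}(x)\big)\quad\text{for all }t.
\end{equation}

\emph{One success is enough.} Let $\cG_i\subset B^c(\delta)$ be the set of parameters given by Proposition~\ref{p.strip} for $\Phi_i$. The events $w_{z_i}\in\cG_i$ are independent. The probability that none of them occurs is at most $(1-s^{a/6})^J\leq\exp(-s^{-a/6})$.

Suppose that $w_{z_i}\in\cG_i$, and let $y=\Phi_i(t,w_{z_i})$ satisfy (i)--(iii). We check that $f^jy$ avoids the support of $\psi_\omega$ for $0\leq j\leq n-T-m$.
\begin{itemize}
\item[--] The point $\Phi_i(0,0)$ is $O(\delta)$-close to $f^Ty_i\in K_2$. By (i), for $j\leq n_0$ we have $d(f^jy,K_2)\leq\rho+O(L^{n_0}\delta)$, so $f^jy$ is far from $Y$.
\item[--] Let $n_0\leq j\leq n-T-m$. If $f^jy$ were $O(s)$-close to $Y$, the iterates of $y$ at times $j+T,\dots,j+T+m$ would all be $O(s)$-close to $K_2$. By (ii) one of them is in $\widehat G$, which is impossible for small $s$.
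\end{itemize}
So the orbits of $y$ under $f$ and $g$ agree up to time $n-T-m$. The number of remaining steps is bounded, hence $g^{n+n_1}y$ is $O(\delta)$-close to $f^{n+n_1}y\in V_0$, and lies in $V_1$. Together with \eqref{e.leaf}, this proves the lemma.
\end{proof}

\subsection{All leaves}
Since $n_2=O(\log(1/s))$, the Lipschitz constant of $g^{n_2}$ is at most a fixed power of $1/s$. By Lemma~\ref{l.holder}, there is $C_3$ such that, for small $s$, if $d(x,x')\leq s^{C_3}$ and $g^{n_2}(\W^{uu}_{g,2\rho}(x'))$ meets $V_1$, then $g^{n_2}(\W^{uu}_g(x))$ meets $V$.

Take an $s^{C_3}$-dense subset of $K_0$ with $O(s^{-dC_3})$ points. For small $s$, the sum over this subset of the probabilities in Lemma~\ref{l.single} is less than $1$. So there is $\omega$ such that $g^{n_2}(\W^{uu}_g(x))$ meets $V$ for every $x\in K_0$. Since $g(K_0)=K_0$, every leaf of $\W^{uu}_g$ through $K_0$ meets $V$.

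Now let $W$ be any leaf of $\W^{uu}_g$. For small $s$ the bundle $E^{uu}_g$ lies in $\cC^{uu}_{\theta_1}$. By Lemma~\ref{l.two}, the leaf $g^{-p}(W)$ meets $K_1$ for every $p\geq0$. Hence $W$ meets $g^p(K_1)=f^p(K_1)$ for every $p$, and $\overline W$ meets $K_0$. The closure $\overline W$ is a union of leaves, so it meets $V$, and so does $W$. This proves Theorem~\ref{t.E}.\qed

\subsection{Proof of Proposition~\ref{p.nonint}}
Consider the following property of a map close to $f$:
\begin{itemize}
\item[$(*)$] there are points $x$, $x'\in\W^s(x)$ and $y'\in\W^{uu}(x')$, with both leaf distances less than $2\rho$, such that $\W^s_{R_0}(y')\cap\W^{uu}_{R_0}(x)=\emptyset$.
\end{itemize}
It is $C^1$ open. It excludes the integrability of $E^{uu}\oplus E^s$, since inside an integral leaf these two disks would be transverse and would meet. So we may assume that $f$ does not satisfy $(*)$, and we must create it.

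The set $K_0$ is infinite. Otherwise $K_1$ would lie in finitely many leaves of $\W^s$. As $u+\dim E^s<d$, almost every small translate of a plaque in a chart would miss $K_1$, against Lemma~\ref{l.two}(1). A homeomorphism of an infinite compact metric space is never positively expansive \cite{CK}. So the hyperbolic set $K_0$ contains distinct points $x,x'$ that are arbitrarily close in a stable leaf.

Pick $y\in Y\cap\W^{uu}_\rho(x)$. Since $(*)$ fails, $\W^s_{R_0}(y)$ meets $\W^{uu}_{R_0}(x')$ at a point $y'$. It is distinct from $y$, and $d(y,y')<\sigma$ if $x'$ is close to $x$. By \eqref{e.Y}, $y'$ is not on the orbit of $y$. The orbits of $x,x',y,y'$ accumulate only on $K_1\cup K_2$, so a small closed ball about $y$ contains no other point of their closures.

Let $\psi$ be the time-one map of a field $X_{y,w}$ as in \S\ref{ss.random}, supported in this ball, with $w\neq0$ very small. For $g=\psi\circ f$, we still have $x'\in\W^s_g(x)$, $y'\in\W^{uu}_g(x')$ and $y\in\W_g^s(y')$. The disks $\W^s_{g,R_0}(y')$ and $\W^{uu}_{g,R_0}(x)$ can only meet very close to $y$. There the first coincides with the local stable manifold of $y$ for $f$. The second is the local strong unstable manifold of $y$ for $f$, translated by a nonzero vector of $E^c(y)$. They are disjoint, so $g$ satisfies $(*)$.\qed

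\part{Rigidity of laminations on nilmanifolds}

This part does not use Part~\ref{part1}. We fix $f\in\cA^r_1(M)$, with $r>1$ and $M=\Gamma\backslash N$.

We work on the universal cover, which we identify with $N$ by a lift of $h$. The lift of $f$ becomes the automorphism $A$. Its stable and unstable leaves become the cosets $xN^s$ and $xN^u$. Derivatives and lengths still refer to the smooth structure and the metric of $f$. Recall that multiplication $N^u\times N^s\to N$ is a homeomorphism, and that all stable and unstable leaves are dense in $M$. For the standard facts on lattices in nilpotent groups, see \cite[Chapter II]{Rag}.

A \emph{character} will mean a continuous homomorphism $N\to\RR$. A character is \emph{unstable} if it is nonzero and vanishes on $N^s$. For such a character $\tau$, we set $H_\tau=N^u\cap\ker\tau$, a connected subgroup of codimension one in $N^u$.

\section{Affine coordinates and walls}

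\subsection{The space of strong leaves in an unstable leaf}
Let $e^c$ be a continuous unit vector field spanning $E^c$ on the universal cover, and write $Df\,e^c=\beta\, e^c\circ f$. The function $\beta$ is H\"older continuous and $|\beta|>1$. Put $\beta_n(x)=\beta(x)\cdots\beta(f^{n-1}x)$ and, for $y\in\W^u(x)$,
\[
\Delta_x(y)=\prod_{j\geq1}\frac{\beta(f^{-j}x)}{\beta(f^{-j}y)}>0.
\]
The next lemma is a form of non-stationary linearization. Similar coordinates are used on $\TT^3$ in \cite{ALOS}.

\begin{lemma}\label{l.xi}
There are surjective $C^1$ submersions $\xi_x\colon\W^u(x)\to\RR$, with $\xi_x(x)=0$ and $\xi_x(y)$ continuous in $(x,y)$, such that:
\begin{enumerate}
\item $\xi_{fx}\circ f=\beta(x)\xi_x$, and $\xi_{\gamma x}\circ\gamma=\pm\xi_x$ for $\gamma\in\Gamma$;
\item $\xi_y=(\xi_x-\xi_x(y))/\Delta_x(y)$ for $y\in\W^u(x)$;
\item each level set of $\xi_x$ is a leaf of $\W^{uu}$, and the sets $\{\xi_x>0\}$ and $\{\xi_x<0\}$ are connected.
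\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta$ be the continuous $1$-form with kernel $E^{uu}\oplus E^s$ and $\vartheta(e^c)=1$. On $\W^u(x)$ we have, locally uniformly,
\[
\Delta_x\vartheta=\lim_{n\to\infty}\beta_n(f^{-n}x)\,(f^{-n})^*\vartheta.
\]
Let $\zeta$ be a piecewise $C^1$ loop in $\W^u(x)$. By domination and bounded distortion, $f^{-n}\zeta$ has length $O(1/|\beta_n(f^{-n}x)|)$. The integral of $\vartheta$ over a loop of length $l\to0$ is $o(l)$, because in a chart $\vartheta$ is uniformly close to a constant form along the loop. So the integral of $\Delta_x\vartheta$ over $\zeta$ vanishes, and we may define $\xi_x(y)=\int_x^y\Delta_x\vartheta$.

Continuity, (1) and (2) are immediate, and the kernel of $d\xi_x$ is $E^{uu}$. On a neighborhood of $x$ of uniform size, $\xi_x$ is $C^1$ close to a nonzero linear form. Its image therefore contains a uniform interval about $0$. Moreover two points near $x$ at which $\xi_x$ has the same sign ($+$, $-$ or $0$) are joined by a $C^1$ path on which it keeps that sign. Applying this at $f^{-n}x$ and using (1) gives surjectivity, the connectedness of the two sides, and $\xi_x^{-1}(0)=\W^{uu}(x)$. The other levels are handled by (2).
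\end{proof}

\subsection{Walls}
A \emph{wall} is a pair $U=(U^+,U^-)$ of nonempty open subsets of $N$, each of which is the complement of the closure of the other. Two walls $U,U'$ \emph{cross} if each side of $U$ meets each side of $U'$. The group $N$ acts on walls by left translation, and the set of $z\in N$ such that $zU$ crosses $U'$ is open. We will use the following observation:
\begin{equation}\label{e.nested}
\begin{gathered}
\text{if $U,U'$ do not cross, $U^+\cap U'^+\neq\emptyset$ and $U^-\cap U'^-\neq\emptyset$,}\\
\text{then $U^+\subset U'^+$ or $U'^+\subset U^+$.}
\end{gathered}
\end{equation}

Each $x\in N$ defines a wall $U_x$ by
\[
U_x^\pm=\{y\in\W^u(x):\pm\xi_x(y)>0\}\cdot N^s.
\]
Its sides are connected and invariant under right multiplication by $N^s$. Their common boundary is $\W^{uu}(x)N^s$, a global version of the brush of \cite{ACW}. We have $\gamma U_x=U_{\gamma x}$ for $\gamma\in\Gamma$, up to exchanging the sides. If $U_x$ and $U_{x'}$ cross, each side of $U_x$ meets the boundary of $U^+_{x'}$, by connectedness. Hence:
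\begin{equation}\label{e.path}
\text{if $U_x$ crosses $U_{x'}$, then $\W^{uu}(x')$ contains a path from $U_x^-$ to $U_x^+$.}
\end{equation}

A leaf $\W^{uu}(x)$ is \emph{flat} if some unstable character $\tau$ is constant on it. In that case $\W^{uu}(x)=xH_\tau$, since the leaf disconnects $xN^u$ and no proper subset of $xH_\tau$ does.

\section{Crossing versus flatness}

\subsection{Crossing walls}

\begin{proposition}\label{p.drift}
Let $\Lambda$ be an invariant $uu$-lamination, with lift $\widetilde\Lambda\subset N$. Suppose that for every $x\in\widetilde\Lambda$ there is $x'\in\widetilde\Lambda$ such that $U_x$ crosses $U_{x'}$. Then $\Lambda=M$.
\end{proposition}

\begin{proof}
Project the path given by \eqref{e.path} to $\W^u(x)$ along stable leaves. On the projection, $\xi_x$ takes all values in an interval about $0$. The same path serves for all points near $x$. Since $\Lambda$ is compact, there are $\eps_0>0$ and compact sets $C^u\subset N^u$, $C^s\subset N^s$ such that, for all $x\in\widetilde\Lambda$ and $|t|\leq\eps_0$,
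\begin{equation}\label{e.partner}
\text{there is $y\in xC^u$ with $\xi_x(y)=t$ and $yC^s\cap\widetilde\Lambda\neq\emptyset$.}
\end{equation}

For $x\in N$ let $S_x=\xi_x(\widetilde\Lambda\cap\W^u(x))$. By Lemma~\ref{l.xi}, the set $\{(x,t):t\in S_x\}$ is closed, and $S_{fx}=\beta(x)S_x$. We prove by induction on $k\geq0$ that
\begin{equation}\label{e.AP}
\{0,t,2t,\dots,kt\}\subset S_x\quad\text{for some $x\in\widetilde\Lambda$ and $t\neq0$.}
\end{equation}
The case $k=0$ is clear. Assume \eqref{e.AP} for $k$. Iterating backwards, we can make $t$ as small as we wish. Take $y$ as in \eqref{e.partner} with $\xi_x(y)=-t$. Then $S_y$ contains $t',2t',\dots,(k+1)t'$, where $t'=t/\Delta_x(y)=O(t)$. Choose $p$ so that
\[
1\leq|\beta_p(y)t'|\leq\max|\beta|.
\]
As $t\to0$ we have $p\to\infty$, and so $d(f^py,\widetilde\Lambda)\to0$. Translate $f^py$ by $\Gamma$ into a compact set and pass to a limit. The limit point belongs to $\widetilde\Lambda$ and satisfies \eqref{e.AP} for $k+1$.

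Applying an iterate of $f$, we can arrange that $1\leq|kt|\leq\max|\beta|$ in \eqref{e.AP}. Letting $k\to\infty$, we find $x$ such that $S_x$ contains an interval. So $\Lambda$ contains an open subset of an unstable leaf. The forward iterates of this subset have dense union in $M$.
\end{proof}

\subsection{Walls that do not cross their translates}
The next statement involves only $A$. Its proof uses a translation number, in the spirit of H\"older's theorem on ordered groups and of \cite{Plante}.

\begin{proposition}\label{p.flat}
Let $U$ be a wall whose sides are invariant under right multiplication by $N^s$. Suppose that $U$ crosses none of the walls $\gamma U$, $\gamma\in\Gamma$. Then $U^+=\{\tau>t_0\}$ for some unstable character $\tau$ and some $t_0\in\RR$.
\end{proposition}

\begin{proof}
Divide $N$ by the largest term of its upper central series that preserves $U$. The lattice, the automorphism and the hypotheses all descend to the quotient. So we may assume that the center $Z$ of $N$ does not preserve $U$.

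The map $A$ induces a hyperbolic automorphism of the torus $Z/(Z\cap\Gamma)$. Hence $(Z\cap\Gamma)(Z\cap N^s)$ is dense in $Z$. The elements of $Z\cap N^s$ preserve $U$, since they are central. It follows that
\[
zU\text{ does not cross }\gamma U,\quad\text{for all }z\in Z,\ \gamma\in\Gamma.
\]

\emph{A monotone direction.} Take a one-parameter subgroup $(z_t)$ of $Z$ that does not preserve $U$. The set $\{t:z_tU^+\subset U^+\}$ is a closed semigroup. By \eqref{e.nested}, it contains $t$ or $-t$ for every small $t$. After reversing time if necessary, it contains $[0,\infty)$.

Let $W$ be the set of points whose orbit under $(z_t)$ meets both sides of $U$. It is open, nonempty, and invariant under $(z_t)$ and under right multiplication by $N^s$. For $x\in W$, the point $z_tx$ lies in $U^+$ for $t$ near $+\infty$, and in $U^-$ for $t$ near $-\infty$.

\emph{The translation number.} Suppose that $W\cap\gamma W$ contains a point $x$. Looking at the two ends of the orbit of $x$, we see that \eqref{e.nested} applies to $z_tU$ and $\gamma U$, for every $t$. So the closed sets
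\[
\{t:z_tU^+\subset\gamma U^+\}\quad\text{and}\quad\{t:\gamma U^+\subset z_tU^+\}
\]
cover $\RR$. The orbit of $x$ also shows that the first omits all $t$ near $-\infty$, and the second all $t$ near $+\infty$. They therefore intersect. Thus $\gamma U=z_tU$ for some $t$, and $\gamma W=W$.

We have shown that two translates of $W$ by $\Gamma$ are disjoint or equal. They cover $N$, because stable leaves are dense in $M$. Since $N$ is connected, $W=N$. So for every $\gamma\in\Gamma$ there is $\tau(\gamma)\in\RR$ with $\gamma U=z_{\tau(\gamma)}U$, and it is unique by monotonicity. The map $\tau$ is a homomorphism on $\Gamma$, and it extends to a character of $N$.

\emph{Conclusion.} Put $\phi(x)=\sup\{t:x\in z_tU^+\}$. As $W=N$, this function is finite and locally bounded. It is lower semicontinuous and invariant under right multiplication by $N^s$. It satisfies $U^+=\{\phi>0\}$ and $\phi(\gamma x)=\phi(x)+\tau(\gamma)$.

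Thus $\phi-\tau$ descends to a bounded function on $M$. Boundedness along a stable leaf forces $\tau(N^s)=0$. The sets $\{\phi-\tau\leq t\}$ are then closed unions of stable leaves, so each is empty or equal to $M$. Hence $\phi-\tau$ is constant. Finally $\tau\neq0$, since both sides of $U$ are nonempty.
\end{proof}

\section{Classification: proofs of Theorems~\ref{t.B} and~\ref{t.D}}

\subsection{Homogeneous leaves}

\begin{lemma}\label{l.homog}
Let $\tau$ be an unstable character such that $H=H_\tau$ is $A$-invariant. Either every orbit of $H$ is dense in $M$, or $A$ has a codimension one factor $\pi$ such that $H=N^u\cap\ker\pi$ and the orbit closures of $H$ are the fibers of $\pi$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the group of characters that are integral on $\Gamma$ and vanish on $H$. Suppose first that $\Xi=0$. There are countably many integral characters, so $H$ contains a one-parameter subgroup on which no nonzero integral character vanishes. By Green's theorem \cite{AGH}, the flow of such a subgroup on $M$ is minimal.

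Otherwise, a basis of $\Xi$ defines a homomorphism $\pi\colon N\to\RR^q$. Since $\Xi$ is a primitive subgroup of $\operatorname{Hom}(\Gamma,\ZZ)$, we have $\pi(\Gamma)=\ZZ^q$. So the fibers of the induced map $M\to\TT^q$ are the orbits of the connected group $N'=\ker\pi$. Since $\Xi$ is $A$-invariant, $\pi\circ A=B\circ\pi$ for a hyperbolic $B\in GL(q,\ZZ)$. The unstable space $\pi(N^u)$ of $B$ is nonzero, as $|\det B|=1$. It has dimension at most one, as $\pi(H)=0$. Thus $\pi$ is a codimension one factor, and $H=N^u\cap N'$.

We have $N'=H(N'\cap N^s)$, and the fibers have bounded diameter. So there is a compact set $C^s\subset N^s$ such that $p'\in pHC^s$ whenever $p,p'\in M$ lie in the same fiber. Applying this to $A^{-n}p$ and $A^{-n}p'$ gives $p'\in pHA^n(C^s)$ for all $n$. Hence $p'\in\overline{pH}$.
\end{proof}

\subsection{Existence of an invariant lamination}

\begin{lemma}\label{l.upgrade}
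If $M$ is the only invariant $uu$-lamination, then $\W^{uu}$ is minimal.
\end{lemma}

\begin{proof}
The union of the flat leaves is invariant under $\Gamma$ and $f$. It is closed, since unstable characters can be normalized to lie in a compact set. So either all leaves are flat, or none is.

Suppose that all leaves are flat, and write $\W^{uu}(x)=xH(x)$. The level sets in $N^u$ of two non-proportional unstable characters always intersect, so $H(x)$ is constant along unstable leaves. It is also continuous and $\Gamma$-invariant, hence equal to a constant $H$, which is $A$-invariant. In the second case of Lemma~\ref{l.homog}, the fiber $\pi^{-1}(0)$ would be an invariant $uu$-lamination different from $M$. So $\W^{uu}$ is minimal.

Suppose that no leaf is flat. By Proposition~\ref{p.flat} and \eqref{e.path}, for each $x\in N$ some leaf $\W^{uu}(\gamma x)$ contains a path from $U_x^-$ to $U_x^+$. For $x_1,x_2$ near $x$, a nearby path in $\W^{uu}(\gamma x_2)$ goes from $U_{x_1}^-$ to $U_{x_1}^+$, and so meets $\W^{uu}(x_1)N^s$. By compactness there are $\eta>0$ and a compact set $C^s\subset N^s$ such that, in $M$,
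\[
d(x_1,x_2)<\eta\ \Longrightarrow\ \W^{uu}(x_1)C^s\cap\W^{uu}(x_2)\neq\emptyset.
\]

Let $\Omega_1,\dots,\Omega_k$ be $uu$-laminations, with $k$ larger than the cardinality of any $\eta$-separated subset of $M$. For each $n$, two of the sets $f^{-n}(\Omega_i)$ are at distance less than $\eta$. So $\Omega_iA^n(C^s)$ meets $\Omega_j$ for some $i\neq j$. Letting $n\to\infty$, we see that two of the $\Omega_i$ intersect.

There are therefore only finitely many minimal $uu$-laminations. Their union is an invariant $uu$-lamination, so it equals $M$. They are disjoint and $M$ is connected, so there is only one.
\end{proof}

\subsection{Proofs of Theorem~\ref{t.B} and Corollary~\ref{c.C}}
Suppose that $\W^{uu}$ is not minimal. By Lemma~\ref{l.upgrade} there are invariant $uu$-laminations $\Lambda\neq M$. Take any of them.

By Proposition~\ref{p.drift}, there is $x_0\in\widetilde\Lambda$ such that $U_{x_0}$ crosses none of the walls $U_x$, $x\in\widetilde\Lambda$. In particular it crosses none of its translates. Proposition~\ref{p.flat} gives $U_{x_0}^+=\{\tau>t_0\}$ for an unstable character $\tau$.

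Let $x\in\widetilde\Lambda$. The wall $U_x$ crosses none of the walls $\gamma U_{x_0}$. The group $\tau(\Gamma)$ is dense in $\RR$, because $\Gamma N^s$ is dense in $N$. So $U_x$ crosses none of the walls $(\{\tau>t\},\{\tau<t\})$, $t\in\RR$. Every point of $\W^{uu}(x)$ is in the closure of both sides of $U_x$. Hence $\tau$ cannot take two different values on this leaf, and
\[
\W^{uu}(x)=xH_\tau\quad\text{for all }x\in\widetilde\Lambda.
\]
Since $\Lambda$ is invariant, $A(H_\tau)=H_\tau$. Since $\Lambda\neq M$, we are in the second case of Lemma~\ref{l.homog}, which gives $\pi$ and both conclusions.

It remains to see that one factor serves for all $\Lambda$. As $f$ is transitive, the union of two invariant $uu$-laminations different from $M$ is again different from $M$. Applying the above to this union shows that they have the same group $H_\tau$. This proves Theorem~\ref{t.B}.

For Corollary~\ref{c.C}, suppose again that $\W^{uu}$ is not minimal. The characteristic polynomial of $B$ divides that of $f^*$ on $H^1(M,\QQ)$. It has exactly one root outside the unit circle, and so does one of its irreducible factors. If $M=\TT^d$ and $A$ is irreducible, this is impossible, since $\dim E^u\geq2$.\qed

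\subsection{Proof of Theorem~\ref{t.D}}
If $H_\tau$ is $A$-invariant, then $\tau\circ A=\mu\tau$ for a real number $\mu$ with $|\mu|>1$. We need one more fact about the case where all leaves are flat. Related spectral consequences of joint integrability on tori are studied in \cite{GS}.

\begin{lemma}\label{l.simple}
Suppose that $\W^{uu}(x)=xH_\tau$ for all $x\in N$. Then $\mu$ is a simple eigenvalue of $A$ on the Lie algebra of $N^u$.
\end{lemma}

\begin{proof}
Otherwise the Lie algebra of $H_\tau$ contains a vector $v\neq0$ with $Av=\mu v$. Choose $v'$ in the Lie algebra of $N^u$ with $\tau(\exp v')=1$, and let $e$ be the identity of $N$. The function $t\mapsto\xi_e(\exp tv')$ is continuous and injective, hence monotone. So for each $n$ there is an interval $[t_n,t_n+|\mu|^{-n}]\subset[0,1]$ on which it varies by $O(|\mu|^{-n})$.

Let $y=\exp(t_nv')\exp(tv)$ with $t\in[0,1]$. By Lemma~\ref{l.xi}(2), we have $\xi_y=O(|\mu|^{-n})$ on the leaf $\{\tau=\tau(y)+|\mu|^{-n}\}$ of $N^u$. The image of this leaf under $f^n$ passes through $f^n(y)\exp(\pm v')$. By compactness, $|\xi_{f^ny}|$ is bounded below there. Lemma~\ref{l.xi}(1) now gives $|\beta_n(y)|\geq C^{-1}|\mu|^n$.

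For $|t'|\leq|\mu|^{-n}$, the images under $f^n$ of $y$ and $y\exp(t'v)$ are at bounded distance in a strong unstable leaf. By domination and bounded distortion, there is $\nu<1$ such that
\[
d(y,y\exp(t'v))\leq C\nu^n/|\beta_n(y)|\leq C^2\nu^n|\mu|^{-n}.
\]
Adding $\lceil|\mu|^n\rceil$ such terms, we find that the distance from $\exp(t_nv')$ to $\exp(t_nv')\exp(v)$ tends to $0$. As $t_n\in[0,1]$ and $v\neq0$, this is impossible.
\end{proof}

Let $f_k\to f$ in the $C^1$ topology, in $\cA^r_1(M)$. Suppose that $\W^{uu}_f$ is minimal and that no $\W^{uu}_{f_k}$ is. By structural stability, $f_k$ is conjugate to $A$ by homeomorphisms $h_k$ that converge uniformly to $h$.

By the proof of Theorem~\ref{t.B}, each $f_k$ has a leaf that $h_k$ maps onto an orbit of a group $H_{\tau_k}$. Here $\tau_k$ is an unstable character of norm one, $\tau_k\circ A=\mu_k\tau_k$, and no orbit of $H_{\tau_k}$ is dense. Passing to a subsequence, we may assume that $\mu_k=\mu$ is constant and that $\tau_k\to\tau$.

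By the continuity of plaques, $\tau$ is constant on some lifted leaf of $\W^{uu}_f$. This leaf is dense in $M$, so $\tau$ is constant on every lifted leaf, and $\W^{uu}_f(x)=xH_\tau$ for all $x$. By Lemma~\ref{l.simple}, the eigenvalue $\mu$ is simple, so $\tau_k=\pm\tau$. The leaves of $\W^{uu}_f$ are then orbits of $H_{\tau_k}$, and are not dense. This contradiction proves Theorem~\ref{t.D}.\qed

\end{document}
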